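\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathsf W}
\newcommand{\cas}{\mathsf c}
\newcommand{\bcas}{\bar{\mathsf c}}
\newcommand{\F}{\mathcal F}
\newcommand{\bF}{\bar{\mathcal F}}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Rr}{\mathcal R}
\newcommand{\bm}{\mathbf m}
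\newcommand{\fin}{\hfill$\star$}

\title{\bf The Gross--Taylor expansion of Wilson loops on the sphere\\ via loop equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Gross--Taylor string expansion for the Wilson loops of two-dimensional Yang--Mills theory on the sphere, throughout the strong coupling phase of area $T>\pi^2$. For the group $SU(N)$, the expectation of any product of Wilson loops, with arbitrary intersections, has an asymptotic expansion to all orders in $N^{-2}$, and the coefficients are the sums of the string series. These series converge in every genus once $T$ exceeds a universal constant, and they are summed by analytic continuation for all $T>\pi^2$. To show this, we write the Wilson loops as holomorphic functions of the profile of a random highest weight. We then solve the loop equations of this profile along a path of genus one spectral curves issued from the trivial representation. We also obtain the expansion for $U(N)$, where the sum over the $U(1)$ charge adds theta functions to the string series.
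\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Yang--Mills theory and branched coverings}

Gross and Taylor \cite{GT1,GT2} proposed that two-dimensional Yang--Mills theory with gauge group $SU(N)$ is a string theory: the coefficients of its expansion in $1/N$ should count branched coverings of the underlying surface. The simplest observable shows what this means. Let a simple loop cut the sphere into two discs of areas $t_0$ and $t_1$, and let $H$ be its holonomy. The character expansion gives
\[
\E\Big[\frac1N\Tr H\Big]=\frac1{NZ}\sum_{\lambda}\ \sum_{\lambda'\subset\lambda\otimes\mathbb C^N}d_\lambda\, d_{\lambda'}\,e^{-t_0\bcas(\lambda)/2-t_1\bcas(\lambda')/2},
\]
where $d_\lambda$ and $\bcas(\lambda)$ are the dimension and the Casimir number of an irreducible representation, and $Z$ is the partition function. Let $N$ tend to infinity in each term, keeping the number of boxes of $\lambda$ fixed. One finds \cite[(2.3)]{CNS}
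\begin{equation}\label{eq:intro}
e^{-t_1/2}+e^{-t_0/2}+\Big(\tfrac12t_1^2-t_1-1\Big)e^{-t_1-t_0/2}+\cdots .
\end{equation}
Each term stands for surfaces mapped to the sphere with boundary on the loop, weighted by the exponential of their area. The first two terms are the two discs. The same procedure assigns a series to any family of loops and to any power of $N^{-2}$, the power being fixed by the Euler characteristic of the covering surface \cite{GT2}.

\medskip

On the sphere, this termwise expansion has no a priori justification, because the sum is dominated by diagrams with about $N^2$ boxes. Douglas and Kazakov \cite{DK} found that the model has a phase transition when the total area $T$ equals $\pi^2$, and that the string picture can only describe the strong coupling phase $T>\pi^2$. The resulting conjecture is that, \emph{for $T>\pi^2$, every Wilson loop expectation has a complete expansion in $N^{-2}$ whose coefficients are the sums of the Gross--Taylor series}.

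\medskip

The large $N$ limit of Wilson loops on the sphere was computed in the physics literature in \cite{Bou,DaK}. The transition was established by L\'evy and Ma\"ida \cite{LM}, and Liechty and Wang \cite{LW} obtained the asymptotics of the underlying orthogonal polynomials. Dahlqvist and Norris \cite{DN} proved that the Wilson loops of $U(N)$ converge to a master field; see also Hall \cite{Hall}. Expansions beyond the leading order are known for Wilson loops in the plane \cite{LevyPlane}, for the partition function of the torus \cite{LeM} and for the chiral partition function \cite{Nov}. More recently, L\'evy \cite{Levy26} gave a combinatorial formula for Wilson loops at finite $N$, and Dahlqvist \cite{Dah} studied their limit on closed orientable surfaces. For Wilson loops on the sphere in the strong coupling phase, we know of no earlier proof that goes beyond the leading order, nor of one that identifies the leading order with a string series.

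\subsection{Main results}

Our purpose is to \textbf{prove the Gross--Taylor conjecture for all Wilson loops on the sphere, to all orders and in the whole strong coupling phase}. Let $\W$ be any product of normalized traces of holonomies along loops drawn in a graph on the sphere. Its Gross--Taylor series of order $g$ is written $W_g(v)=\sum_kW_{g,k}v^k$, where the variable $v$ records the number of sheets above one face (Definition~\ref{def:GT}). The physical value is $v=1$.

We prove in Theorem~\ref{thm:main} that, for $T>\pi^2$, each $W_g(v)$ converges near $0$ and continues analytically along $[0,1]$, and that
\[
\E^{SU(N)}[\W]=\sum_{g<K}N^{-2g}\,W_g(1)+O(N^{-2K})\qquad\text{for every }K.
\]
The coefficients are real analytic in the areas of the faces. There is also a constant $T_0$, independent of $g$ and of the loops, such that the series themselves converge at $v=1$ when $T\ge T_0$.

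\medskip

In Theorem~\ref{thm:UN} we treat $U(N)$. There is again an expansion in $N^{-2}$, with the same leading term. Its coefficients involve the derivatives of a theta function attached to the Douglas--Kazakov curve.

\medskip

The proof has two parts. First, $\E[\W]$ is the mean of a function $\bF(\lambda)$ of one random highest weight, and we prove in Proposition~\ref{prop:obs} that
\[
\bF(\lambda)\sim\sum_{g\ge0}N^{-2g}\,\bF_g ,
\]
where the $\bF_g$ are \emph{entire} functions of the moments of the rescaled diagram of $\lambda$. This holds for arbitrary intersections and is the step specific to Wilson loops. Second, the loop equations yield a recursion for the mean of any holomorphic function of the diagram (Proposition~\ref{prop:rec}). This recursion depends analytically on $v$ along $[0,1]$. At $v=1$ it gives the asymptotics of the model. For $|v|\le N^{-3}$, where the termwise expansion is legitimate, it gives the string series.

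\medskip

Several ingredients come from earlier work. The loop equations are those of Nekrasov \cite{Nek}. They were introduced in probability by Borodin, Gorin and Guionnet \cite{BGG}, and Borot, Gorin and Guionnet \cite{BoGG} used them to expand linear statistics of general discrete ensembles. Theta functions arise from sums over filling fractions in \cite{BDE,Eyn}, and on the sphere in \cite{GM,LW}. The contraction rules in Lemma~\ref{lem:poly} are the usual ones for the heat kernel \cite{LevyPlane}, and the reordering of generators there is the recurrence of \cite{KL}; see also \cite{CoNS}. Bounding the coefficients of a polynomial in $1/N$ by crude bounds on its values, as we do in Lemma~\ref{lem:coef}, is the idea of the polynomial method of \cite{CGTV}.

\subsection{Organization of the article}

\begin{itemize}
\item Section~\ref{sec:def} defines the Wilson loop expectations and their string series.
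\item Section~\ref{sec:obs} expresses them through the profile of a highest weight.
\item Section~\ref{sec:loop} derives the loop equations and describes their classical solutions.
\item Section~\ref{sec:SU} turns the loop equations into a recursion and proves the main theorem.
\item Section~\ref{sec:U} sums over the $U(1)$ charge to treat $U(N)$.
\item Section~\ref{sec:ex} returns to the simple loop, and Section~\ref{sec:concl} lists what remains open.
\item Three appendices contain the proofs of Lemma~\ref{lem:coef}, Proposition~\ref{prop:curve} and Lemma~\ref{lem:conc}.
\end{itemize}

\subsection{General notations}

\begin{itemize}
\item We put $\hbar=1/N$ and $\tr=\hbar\Tr$ on $N\times N$ matrices. The matrix units are $E_{kl}$.
\item A \emph{signature} is a sequence of integers $\lambda_1\ge\dots\ge\lambda_N$. It labels an irreducible representation $\pi_\lambda$ of $U(N)$ on a space $V_\lambda$, with character $\chi_\lambda$ and dimension $d_\lambda$. We write $\lambda+n$ for $(\lambda_i+n)_i$.
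\item We put $|\lambda|=\sum_i\lambda_i$ and $\deg\lambda=\sum_i|\lambda_i|$.
\item The Casimir numbers of $U(N)$ and $SU(N)$ are
\[
\cas(\lambda)=\hbar\sum_i\lambda_i(\lambda_i+N+1-2i),\qquad \bcas(\lambda)=\cas(\lambda)-\hbar^2|\lambda|^2\ge0 .
\]
\item A quantity is \emph{negligible} if it is $O(\hbar^K)$ for every $K$. The letter $C$ denotes constants independent of $N$, which may change from line to line.
\end{itemize}

\section{Wilson loops and their string series}\label{sec:def}

In this section we fix the model and state what the string series is.

\subsection{The Yang--Mills measure on the sphere}

The heat kernel of $U(N)$ is $p_t=\sum_\lambda d_\lambda\chi_\lambda e^{-t\cas(\lambda)/2}$. The heat kernel of $SU(N)$ is given by the same formula, with $\bcas$ in place of $\cas$ and with $\lambda$ in
\[
\Lambda_N=\{\lambda:\ \lambda_{\lceil N/2\rceil}=0\}.
\]

\begin{definition}[Wilson observables]
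Let $t_0,\dots,t_f>0$ have sum $T$. We denote by $\E^{U(N)}$ or $\E^{SU(N)}$ the expectation for the probability measure
\[
Z^{-1}\,p_{t_0}(U_1\cdots U_f)\prod_{j=1}^fp_{t_j}(U_j)\,dU_j,\qquad Z=p_T(1).
\]
A \emph{Wilson observable} $\W$ is a finite product of normalized traces of words in $U_1^{\pm1},\dots,U_f^{\pm1}$. We call $r$ the total length of these words and $n_j$ the total exponent of $U_j$, and we put
\[
A=\sum_{j=1}^f t_jn_j,\qquad B=\sum_{j=1}^f t_jn_j^2 .
\]
\fin
\end{definition}

\begin{remark}
Take a connected graph on the sphere with faces of areas $t_0,\dots,t_f$. In a suitable basis of lassos around the faces, the Yang--Mills holonomies have the law above, and every loop in the graph is a word in this basis \cite{Sen,LevyMHF}. The definition therefore covers all finite families of loops in a graph, in all tensor representations.
\end{remark}

Expanding $p_{t_0}$ in characters gives
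\begin{equation}\label{eq:char}
Z\,\E^{SU(N)}[\W]=\sum_{\lambda\in\Lambda_N}d_\lambda^2\,e^{-T\bcas(\lambda)/2}\,\bF(\lambda),
\end{equation}
where
\begin{equation}\label{eq:bF}
\bF(\lambda)=\frac{e^{(T-t_0)\bcas(\lambda)/2}}{d_\lambda}\int_{SU(N)^f}\chi_\lambda(U_1\cdots U_f)\,\W\,\prod_{j=1}^fp_{t_j}(U_j)\,dU_j .
\end{equation}
The same formulas hold for $U(N)$, with $\cas$ in place of $\bcas$ and a sum over all signatures. We denote the corresponding function by $\F(\lambda)$.

\subsection{The Gross--Taylor series}

The elements of $\Lambda_N$ are the composite representations $(\alpha_1,\alpha_2,\dots,0,\dots,-\beta_2,-\beta_1)$ built on two partitions $\alpha$ and $\beta$. Their degree is the total number of boxes. All pairs with at most $k$ boxes occur once $N>2k$.

\begin{definition}[String series]\label{def:GT}
Put $w_v(\lambda)=v^{\deg\lambda}d_\lambda^2e^{-T\bcas(\lambda)/2}$ and $\mathcal Z(v)=\sum_{\lambda\in\Lambda_N}w_v(\lambda)$. Write
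\[
W_N(v)=\frac1{\mathcal Z(v)}\sum_{\lambda\in\Lambda_N}w_v(\lambda)\bF(\lambda)=\sum_{k\ge0}W_{N,k}\,v^k ,
\]
so that $W_N(1)=\E^{SU(N)}[\W]$. Expand each coefficient at large $N$ as $W_{N,k}\sim\sum_{g\ge0}\hbar^{2g}W_{g,k}$. The \emph{Gross--Taylor series} of order $g$ is $W_g(v)=\sum_kW_{g,k}v^k$.
\fin
\end{definition}

\begin{remark}
The coefficient $W_{N,k}$ is a finite expression in composite representations with boundedly many boxes, and its expansion is the one performed in \cite{GT2}. There $W_{g,k}$ is interpreted as a weighted count of coverings with $k$ sheets above the face of area $t_0$. We shall not use this interpretation. The existence of the expansion of $W_{N,k}$ in the stated form is reproved in Theorem~\ref{thm:main}.
\end{remark}

\section{Wilson loops as functions of a profile}\label{sec:obs}

In this section we show that $\bF(\lambda)$ depends on $\lambda$ and $N$ only through the moments of a step function and through $\hbar^2$, and that this dependence is very regular.

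\subsection{Profiles}

\begin{definition}[Profile]
The \emph{particles} of a signature $\lambda$ are $u_i=\hbar(\lambda_i+\frac{N+1}2-i)$. Its \emph{profile} $\rho_\lambda$ is the indicator function of $\bigcup_i[u_i-\frac\hbar2,u_i+\frac\hbar2]$. The discontinuities of $\rho_\lambda$ are its \emph{corners}. We put
\[
\mu_k=\int u^k\rho_\lambda(u)\,du,\qquad q=\mu_1,\qquad
\Y_\lambda(z)=\exp\int\frac{\rho_\lambda(u)\,du}{z-u}=\prod_{i=1}^N\frac{z-u_i+\hbar/2}{z-u_i-\hbar/2}.
\]
The trivial representation has profile $\rho_0=\mathbf 1_{[-1/2,1/2]}$.
\fin
\end{definition}

The profiles are exactly the indicators of unions of $N$ cells of the grid $\frac12+\hbar\mathbb Z$. The function $\Y_\lambda$ is a version of Kerov's generating function \cite{Ker}. Its zeros and poles are the corners and they interlace, so the absolute values of the residues of $\Y_\lambda^{\pm1}$ add up to $1$. One checks that
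\begin{equation}\label{eq:cas}
\mu_0=1,\qquad q=\hbar^2|\lambda|,\qquad \cas(\lambda)=N^2\big(\mu_2-\tfrac1{12}\big),\qquad\bcas(\lambda)=\cas(\lambda)-N^2q^2 .
\end{equation}
Moving a particle one step to the right, across a corner $\xi$, adds $2\xi$ to $\cas$ and $\hbar^2$ to $q$.

\subsection{Taylor coefficients in the areas}

Let $D_{kl}$ be the left invariant derivative in the direction $E_{kl}$, and let $\Delta_j$ be the Laplacian $-\hbar\sum_{k,l}D_{kl}D_{lk}$ acting on $U_j$. Since $\Delta\chi_\lambda=-\cas(\lambda)\chi_\lambda$, we have
\begin{equation}\label{eq:taylor}
\F(\lambda)=\sum_{\bm\in\mathbb N^f}\F_{\bm}(\lambda)\prod_j\frac{(t_j/2)^{m_j}}{m_j!},\qquad
\F_\bm(\lambda)=\frac1{d_\lambda}\prod_j\big(\Delta_j+\cas(\lambda)\big)^{m_j}\big[\chi_\lambda(U_1\cdots U_f)\W\big]\Big|_{U=1}.
\end{equation}
The function in brackets is homogeneous of degree $|\lambda|+n_j$ in $U_j$. The Laplacian of $SU(N)$ thus acts on it as $\Delta_j+\hbar^2(|\lambda|+n_j)^2$, which gives
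\begin{equation}\label{eq:FbF}
\bF(\lambda)=\F(\lambda)\,e^{Aq+\hbar^2B/2}.
\end{equation}
Below we write $m=m_1+\dots+m_f$.

\begin{lemma}[Crude bound]\label{lem:crude}
If $\rho_\lambda$ is supported in $[-L,L]$, then $|\F_\bm(\lambda)|\le N^r\big(2r(L+r)\big)^m$. Consequently $|\bF(\lambda)|\le CN^re^{CL}$.
\end{lemma}

\begin{proof}
Attach one factor of $(\mathbb C^N)^{\otimes r}$ to each letter of $\W$. Let $\Pi_j(U)$ be the unitary operator on $V_\lambda\otimes(\mathbb C^N)^{\otimes r}$ that acts by $\pi_\lambda(U)$ on $V_\lambda$, by $U$ on the factors of the letters $U_j$, by $\bar U$ on the factors of the letters $U_j^{-1}$, and trivially on the others. Up to a factor at most $1$, the function $\chi_\lambda(U_1\cdots U_f)\W$ is a sum of $d_\lambda N^r$ matrix entries of $\Pi_1(U_1)\cdots\Pi_f(U_f)$.

The operator $\Delta_j+\cas(\lambda)$ multiplies $\Pi_j$ by a self-adjoint operator with eigenvalues $\cas(\lambda)-\cas(\lambda')$, where $\lambda'$ runs over the irreducible components of $\Pi_j$. By Pieri's rule, $\lambda'$ is obtained from $\lambda$ by at most $r$ moves of one particle. These eigenvalues are therefore at most $2r(L+r)$ in absolute value. The last claim follows from \eqref{eq:taylor} and \eqref{eq:FbF}.
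\end{proof}

We give the variable $\mu_k$ the weight $k$.

\begin{lemma}[Polynomiality]\label{lem:poly}
There are polynomials $P_{\bm,g}(\mu_1,\dots,\mu_m)$ of weighted degree at most $m$, independent of $N$, such that for all $N$ and all signatures
\[
\F_\bm(\lambda)=\sum_{g=0}^m\hbar^{2g}P_{\bm,g}(\mu_1,\dots,\mu_m).
\]
\end{lemma}

\begin{proof}
Put $X_{kl}=\hbar\,\pi_\lambda(E_{kl})$. Call \emph{monomial of size $n$} a function of the form
\[
\sum_{k_1,l_1,\dots,k_n,l_n}\frac1{d_\lambda}\Tr_{V_\lambda}(\Xi)\ \prod\tr(\text{word}).
\]
Here $\Xi$ is the product $\pi_\lambda(U_1)\cdots\pi_\lambda(U_f)$ with $X_{k_1l_1},\dots,X_{k_nl_n}$ inserted at some places. The words are written in the letters $U_j^{\pm1}$ and $E_{l_1k_1},\dots,E_{l_nk_n}$, each of the latter being used once. The function $d_\lambda^{-1}\chi_\lambda(U_1\cdots U_f)\W$ is a monomial of size $0$. We shall use the contraction rules
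\begin{equation}\label{eq:contr}
\hbar\sum_{k,l}\tr(ME_{kl}M'E_{lk})=\tr M\,\tr M',\qquad
\hbar\sum_{k,l}\tr(ME_{kl})\tr(M'E_{lk})=\hbar^2\tr(MM').
\end{equation}

Apply $\Delta_j+\cas(\lambda)$ to a monomial of size $n$. The term in which both derivatives fall on $\pi_\lambda(U_j)$ cancels $\cas(\lambda)$. The terms in which exactly one does are monomials of size $n+1$. By \eqref{eq:contr}, the remaining terms are monomials of size $n$ multiplied by $\pm1$ or $\pm\hbar^2$. Hence $\F_\bm$ is a combination of monomials of size at most $m$, evaluated at $U=1$, with coefficients in $\mathbb Z[\hbar^2]$ that do not depend on $N$.

We now reorder the factors $X$. The relation $[X_{kl},X_{k'l'}]=\hbar(\delta_{lk'}X_{kl'}-\delta_{kl'}X_{k'l})$ gives
\[
\sum[X_{kl},X_{k'l'}]\otimes E_{lk}\otimes E_{l'k'}
=\hbar\sum X_{kl}\otimes\big(E_{k'l'}\otimes E_{lk}E_{l'k'}-E_{lk}E_{k'l'}\otimes E_{l'k'}\big),
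\]
with sums over all indices. By \eqref{eq:contr}, exchanging two adjacent factors $X$ changes a monomial of size $n$ by monomials of size $n-1$, multiplied by $\pm1$ or $\pm\hbar^2$. By induction on the size, $\F_\bm$ is a polynomial in $\hbar^2$ and in the central elements
\[
M_n=\hbar\sum X_{k_1k_2}X_{k_2k_3}\cdots X_{k_nk_1},
\]
of weighted degree at most $m$ when $M_n$ has weight $n$. Each factor $\hbar^2$ comes either from a Laplacian that does not raise the size or from an exchange that lowers it, so there are at most $m$ of them.

Finally, the formula of Perelomov and Popov \cite{PP} for the eigenvalues of these Casimir elements reads, with $M_0=1$,
\[
1-\sum_{n\ge0}M_nz^{-n-1}=\prod_{i=1}^N\Big(1-\frac{\hbar}{z-\hbar(\lambda_i+N-i)}\Big)=\exp\Big(-\sum_{k\ge0}\mu_k\big(z-\tfrac12\big)^{-k-1}\Big).
\]
Thus $M_n$ is a universal polynomial in $\mu_1,\dots,\mu_n$ of weighted degree at most $n$.
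\end{proof}

Counting the terms in this proof would give factorial bounds, too weak to sum \eqref{eq:taylor} for all areas. The two lemmas together give much more. Let $\|P\|$ denote the sum of the absolute values of the coefficients of a polynomial $P$.

\begin{lemma}[Size of the coefficients]\label{lem:coef}
There is a constant $C_0$, depending only on $r$, such that $\|P_{\bm,g}\|\le C_0^{\,m(g+1)}$ for all $\bm$ and $g$.
\end{lemma}

\begin{proof}
The proof is given in Appendix~\ref{app:coef}.
\end{proof}

\subsection{Expansion of the observable}

\begin{proposition}\label{prop:obs}
There are functions $\bF_g(\mu;t)$, independent of $N$, given by series of polynomials that converge normally on $\{|\mu_k|\le R^k,\ |t_j|\le R\}$ for every $R$, with the following property. For all $K$ and $L$,
\[
\bF(\lambda)=\sum_{g<K}\hbar^{2g}\,\bF_g(\mu;t)+O(\hbar^{2K}),
\]
uniformly over the signatures whose profile is supported in $[-L,L]$.
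\end{proposition}

\begin{proof}
By \eqref{eq:FbF} it suffices to treat $\F$. Define $\F_g$ by replacing $\F_\bm$ with $P_{\bm,g}$ in \eqref{eq:taylor}. For $R\ge1$ and $|\mu_k|\le R^k$, Lemma~\ref{lem:coef} gives $|P_{\bm,g}|\le R^mC_0^{m(g+1)}$. The factorials in \eqref{eq:taylor} then ensure normal convergence.

It remains to show that $|\F_\bm-\sum_{g<K}\hbar^{2g}P_{\bm,g}|\le\hbar^{2K}C^{m+1}$, with $C$ depending on $K$, $L$ and $r$. If $\hbar^2C_0^m\le\frac12$, we sum a geometric series. Otherwise $N^2<2C_0^m$. In that case Lemma~\ref{lem:crude} bounds the left-hand side by $C^{m+1}$, and $1\le\hbar^{2K}(2C_0^m)^K$. Summing over $\bm$ ends the proof.
\end{proof}

\section{Loop equations and spectral curve}\label{sec:loop}

In this section we write the loop equations for the weights $w_v$ and describe the solutions of their classical limit.

\subsection{Definitions}

Let $I_+\subset(0,\infty)$ be a compact interval with $\frac12$ in its interior, and let $I_-=-I_+$. Fix $\varrho_0>0$ with $2\varrho_0<\min I_+$. For $\varrho\in[\varrho_0,2\varrho_0]$, let $\Gamma_\pm^\varrho$ be the positively oriented curve at distance $\varrho$ from $I_\pm$.

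\begin{definition}[Function spaces]
Let $\B'_\varrho$ be the Banach space of pairs $(h_+,h_-)$, where $h_\pm$ is holomorphic outside $\Gamma^\varrho_\pm$, is $\frac12$-H\"older up to this curve and vanishes at infinity. Let $\B_\varrho$ be the subspace on which $h_\pm=O(z^{-2})$. We identify an element of $\B_\varrho$ with the function $\omega=h_++h_-$. For a H\"older function $h$ on $\Gamma^\varrho_\pm$ and for $z$ outside this curve, we put
\[
P_\pm h(z)=\frac1{2\pi i}\oint_{\Gamma^\varrho_\pm}\frac{h(\xi)\,d\xi}{z-\xi}.
\]
The operator $P_\pm$ is bounded, and $P_\pm h=0$ exactly when $h$ extends holomorphically inside the curve.
\fin
\end{definition}

We call $\lambda\in\Lambda_N$ \emph{confined} if $\rho_\lambda-\rho_0$ is supported in $I_+\cup I_-$. The middle particle of $\lambda$ is that of the trivial representation, so for large $N$ this difference has mass zero on each interval. Hence
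\[
\omega_\lambda(z)=\int\frac{\rho_\lambda(u)-\rho_0(u)}{z-u}\,du
\]
belongs to every $\B_\varrho$. We extend the moments to $\B_\varrho$ by $\mu_k(\omega)=\int u^k\rho_0+\frac1{2\pi i}\oint z^k\omega\,dz$, the integral being taken over both curves. In particular $q(\omega)$ is the coefficient of $z^{-2}$ at infinity. By Proposition~\ref{prop:obs}, each $\bF_g$ becomes an entire function on $\B_\varrho$.

\begin{definition}[Classical loop equation]
For $\omega\in\B_\varrho$ and $v\in\mathbb C$, put
\[
e^{y(z)}=\frac{z+1/2}{z-1/2}\,\exp\Big(\omega(z)-\frac T2\big(z-q(\omega)\big)\Big),\qquad \Rr_\pm=v\,e^{\pm y}+e^{\mp y},
\]
and define a holomorphic map $\Nn_v:\B_\varrho\to\B'_\varrho$ by $\Nn_v(\omega)=(P_+\Rr_+,P_-\Rr_-)$. A \emph{regular solution} is a function $\omega_*$ such that, for every $\varrho\in[\varrho_0,2\varrho_0]$, we have $\omega_*\in\B_\varrho$, $\Nn_v(\omega_*)=0$, and the differential of $\Nn_v$ at $\omega_*$ is invertible.
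\fin
\end{definition}

The differential is
\begin{equation}\label{eq:lin}
\delta\longmapsto\Big(P_\pm\Big[S_\pm\Big(\delta+\frac T2q(\delta)\Big)\Big]\Big)_\pm,\qquad S_\pm=\pm\big(v\,e^{\pm y}-e^{\mp y}\big).
\end{equation}

\subsection{Loop equations}

For any signature we put $e^{y_\lambda}=\Y_\lambda(z)e^{-T(z-q)/2}$. This agrees with the definition above when $\lambda$ is confined. We also put
\[
s=Nq=\hbar|\lambda|,\qquad\phi_\xi(z)=-\log\Big(1-\frac{\hbar^2}{(z-\xi)^2}\Big).
\]

\begin{lemma}[Loop equations]\label{lem:loop}
Let $\lambda,\lambda'\in\Lambda_N$. Suppose that $\lambda'$ is obtained from $\lambda$ by moving one particle away from the origin, across a corner $\xi\in I_\pm$. For large $N$, we have $\omega_{\lambda'}=\omega_\lambda\pm\phi_\xi$, $s(\lambda')=s(\lambda)\pm\hbar$, and
\begin{equation}\label{eq:pair}
v\,w_v(\lambda)\Res_{z=\xi}e^{\pm y_\lambda}+w_v(\lambda')\Res_{z=\xi}e^{\mp y_{\lambda'}}=0 .
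\end{equation}
For a confined signature, the poles of $e^{\pm y}$ in $I_\pm$ correspond bijectively to such moves starting from it, and the poles of $e^{\mp y}$ in $I_\pm$ to such moves ending at it.
\end{lemma}

\begin{proof}
The poles of $\Y_\lambda$ are the corners across which a particle can move to the right, and its zeros are those across which a particle can move to the left. These moves do not involve the middle particle, and moving away from the origin raises the degree by one. This gives everything except \eqref{eq:pair}.

Let $\xi\in I_+$, and let $q,q'$ be the first moments of $\lambda,\lambda'$. Weyl's dimension formula gives
\[
\Res_{z=\xi}\Y_\lambda=\hbar\,\frac{d_{\lambda'}}{d_\lambda},\qquad\Res_{z=\xi}\Y_{\lambda'}^{-1}=-\hbar\,\frac{d_\lambda}{d_{\lambda'}}.
\]
By \eqref{eq:cas}, $\bcas(\lambda')-\bcas(\lambda)=2\xi-q-q'$. Hence $w_v(\lambda')=v\,w_v(\lambda)(d_{\lambda'}/d_\lambda)^2e^{-T(2\xi-q-q')/2}$, and \eqref{eq:pair} follows. For $\xi\in I_-$ the same computation applies to the move from $\lambda'$ back to $\lambda$, which goes to the right.
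\end{proof}

\subsection{Classical solutions}

At $v=0$, the function $\omega=0$ solves $\Nn_0(\omega)=0$. The next proposition connects it to the solution of Douglas and Kazakov at $v=1$.

\begin{proposition}[Spectral curves]\label{prop:curve}
\begin{enumerate}
\item[(a)] Let $T>\pi^2$. There are $0<b<a$ and an even probability density $\rho_*$, equal to $1$ on $[0,b]$, strictly between $0$ and $1$ on $(b,a)$ and zero beyond, such that
\[
V_*(u)=\frac T2u^2-2\int\log|u-u'|\,\rho_*(u')\,du'
\]
is constant on $[b,a]$ and strictly increasing on $[0,b]$ and on $[a,\infty)$. Take $I_+=[\epsilon,L]$, with $\epsilon$ small enough and $L$ large enough. For $\varrho_0$ small, there is a real analytic path of regular solutions $\omega_*(v)$, $0\le v\le1$, with
\[
\omega_*(0)=0,\qquad\omega_*(1)=\int\frac{\rho_*(u)-\rho_0(u)}{z-u}\,du .
\]
At $v=1$, with $\sigma(z)=\sqrt{(z^2-a^2)(z^2-b^2)}\sim z^2$ and $c=\frac{a^2+b^2}2-\frac2T$, one has
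\begin{equation}\label{eq:dy}
y'(z)=-\frac T2\,\frac{z^2-c}{\sigma(z)},\qquad\int_b^a\frac{u^2-c}{|\sigma(u)|}\,du=\frac{2\pi}T ,
\end{equation}
and $S_\pm/\sigma$ is holomorphic without zeros inside $\Gamma_\pm^\varrho$.
\item[(b)] There is an absolute constant $T_0>\pi^2$ with the following property. For $T\ge T_0$, take $I_+=[\frac12-\frac1T,\frac12+\frac1T]$ and $\varrho_0=\frac1T$. Then there is a holomorphic family of regular solutions $\omega_*(v)$, $|v|<2$, with $\omega_*(0)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The proof is given in Appendix~\ref{app:curve}.
\end{proof}

\section{The expansion for $SU(N)$}\label{sec:SU}

In this section we solve the loop equations recursively around a regular solution. We do so in two settings at once:
\begin{itemize}
\item[(A)] $T>\pi^2$ and $v=1$, with the data of Proposition~\ref{prop:curve}(a);
\item[(B)] $v$ complex with $|v|\le\hbar^3$, and $\omega_*(v)$ the holomorphic continuation of a regular solution $\omega_*(0)=0$.
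\end{itemize}

\subsection{Concentration}

For $\eta>0$, let $\G(\eta)$ be the set of confined signatures with $\|\omega_\lambda-\omega_*(v)\|<\eta$ in $\B_{\varrho_0}$. Let $\G^\circ(\eta)$ be the set of elements of $\G(\eta)$ that remain in $\G(\eta)$ when any one particle is moved across a corner.

\begin{lemma}\label{lem:conc}
In setting (A), with $\epsilon$ small and $L$ large enough, and uniformly in setting (B), we have $\sum_\lambda|w_v(\lambda)|\le2|\mathcal Z(v)|$ for large $N$. Moreover, for every $\eta>0$, the quantity
\[
\frac1{|\mathcal Z(v)|}\sum_{\lambda\in\Lambda_N\setminus\G^\circ(\eta)}|w_v(\lambda)|\,\big(1+|q|+|\bF(\lambda)|\big)
\]
is negligible.
\end{lemma}

\begin{proof}
The proof is given in Appendix~\ref{app:conc}.
\end{proof}

For $F$ holomorphic near $\omega_*(v)$ in some $\B_\varrho$, and for $\theta\in\mathbb R$, we put
\[
\langle F\rangle_\theta=\frac1{\mathcal Z(v)}\sum_{\lambda\in\G(\eta)}w_v(\lambda)\,e^{i\theta s}F(\omega_\lambda),
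\]
with $\eta$ small. By Lemma~\ref{lem:conc}, changing $\eta$ changes this by a negligible amount. The parameter $\theta$ will be needed only for $U(N)$.

\subsection{The recursion}

Fix a strictly decreasing sequence $\varrho_1>\varrho_2>\cdots$ in $(\varrho_0,2\varrho_0]$.

\begin{proposition}[Recursion]\label{prop:rec}
To a regular solution $\omega_*$ and a function $F$ holomorphic near it in $\B_{\varrho_1}$, one can attach polynomials $F_n(\theta)$, $n\ge0$, with the following properties.
\begin{enumerate}
\item $F_0=F(\omega_*)$, $\deg F_n\le n$ and $F_n(-\theta)=(-1)^nF_n(\theta)$.
\item Each $F_n$ depends holomorphically on $v$, on $T$, and on any parameter on which $F$ depends holomorphically.
\item In settings (A) and (B), for every $K$,
\begin{equation}\label{eq:rec}
\langle F\rangle_\theta=\langle1\rangle_\theta\sum_{n<K}\hbar^nF_n(\theta)+O\big(\hbar^K(1+|\theta|)^K\big).
\end{equation}
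\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: dividing by the loop equation.} Let $F$ be holomorphic near $\omega_*$ in $\B_{\varrho_j}$. The map $\Nn=\Nn_v$ is biholomorphic from a neighbourhood of $\omega_*$ onto a ball around $0$ in $\B'_{\varrho_j}$. Define a linear form on $\B'_{\varrho_j}$, holomorphic in $\omega$, by
\[
\Psi(\omega)=\int_0^1D\big(F\circ\Nn^{-1}\big)\big(\tau\Nn(\omega)\big)\,d\tau .
\]
It satisfies
\begin{equation}\label{eq:had}
F(\omega)=F(\omega_*)+\Psi(\omega)\big[\Nn(\omega)\big].
\end{equation}

\textbf{Step 2: summation by parts.} For $\xi$ inside $\Gamma_\pm^{\varrho_j}$, let $e_\xi\in\B'_{\varrho_j}$ have $\pm$ component $1/(z-\xi)$ and other component $0$. For a confined signature,
\[
\Nn(\omega_\lambda)=\sum_\pm\sum_{\xi\in I_\pm}\Big(v\Res_{z=\xi}e^{\pm y_\lambda}+\Res_{z=\xi}e^{\mp y_\lambda}\Big)e_\xi .
\]
Insert this in \eqref{eq:had}, multiply by $w_v(\lambda)e^{i\theta s}$ and sum over $\G(\eta)$, with $\eta$ so small that $\Psi$ is bounded near the closed ball. By Lemma~\ref{lem:loop}, we may re-index the terms containing $\Res e^{\mp y}$ by the starting point of the corresponding move.

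The only error comes from moves with exactly one end in $\G(\eta)$. That end lies outside $\G^\circ(\eta)$. By \eqref{eq:pair}, the term can be written with the weight of that end, and the residues have a bounded sum. The error is therefore negligible by Lemma~\ref{lem:conc}. Writing the sums over $\xi$ as contour integrals, we obtain, up to a negligible error,
\begin{equation}\label{eq:stein}
\langle F\rangle_\theta=F(\omega_*)\langle1\rangle_\theta+\langle\mathcal DF\rangle_\theta ,
\end{equation}
where
\begin{equation}\label{eq:D}
\mathcal DF(\omega)=\sum_\pm\frac v{2\pi i}\oint_{\Gamma_\pm^{\varrho_{j+1}}}e^{\pm y(\xi)}\Big(\Psi(\omega)-e^{\pm i\theta\hbar}\,\Psi(\omega\pm\phi_\xi)\Big)[e_\xi]\,d\xi .
\end{equation}

\textbf{Step 3: iteration.} For $\xi$ on or inside $\Gamma_\pm^{\varrho_{j+1}}$, the element $\phi_\xi\in\B_{\varrho_j}$ is holomorphic in $\xi$ and in $\hbar^2$, and it vanishes at $\hbar=0$. Taylor's formula gives, near $\omega_*$ in $\B_{\varrho_{j+1}}$,
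\[
\mathcal DF=\sum_{1\le n<K}\hbar^n\,\mathcal D_nF+O\big(\hbar^K(1+|\theta|)^K\big).
\]
Each $\mathcal D_nF$ is holomorphic near $\omega_*$ in $\B_{\varrho_{j+1}}$, and is a polynomial in $\theta$ of degree at most $n$ and of the parity of $n$. We may therefore apply \eqref{eq:stein} to its coefficients, and so on. Every application gains a power of $\hbar$. After at most $K$ steps we get \eqref{eq:rec}, with
\[
F_n=\sum_{n_1+\dots+n_l=n}\big(\mathcal D_{n_l}\cdots\mathcal D_{n_1}F\big)(\omega_*).
\]
This formula involves finitely many of the spaces $\B_{\varrho_j}$. In each of them, $\omega_*$ and $\Nn^{-1}$ depend holomorphically on $(v,T)$ by the implicit function theorem. This proves the second property, and it makes the estimates uniform in setting (B).
\end{proof}

\subsection{The main theorem}

\begin{theorem}[Gross--Taylor expansion of Wilson loops]\label{thm:main}
Let $\W$ be a Wilson observable and let $T=t_0+\dots+t_f>\pi^2$.
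\begin{enumerate}
\item Each $W_{N,k}$ has an asymptotic expansion $\sum_{g\ge0}\hbar^{2g}W_{g,k}$. Each series $W_g(v)$ converges near $0$ and continues analytically along $[0,1]$.
\item For every $K$,
\[
\E^{SU(N)}[\W]=\sum_{g<K}N^{-2g}\,W_g(1)+O(N^{-2K}).
\]
\item The coefficients $W_g(1)$ are real analytic in $(t_0,\dots,t_f)$ on the region $T>\pi^2$.
\item There is an absolute constant $T_0$ such that, for $T\ge T_0$ and for all $g$ and $\W$, the series $\sum_kW_{g,k}$ converges absolutely to $W_g(1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the path $\omega_*(v)$ of Proposition~\ref{prop:curve}(a), and apply Proposition~\ref{prop:rec} to each entire function $\bF_g$. At $\theta=0$ the odd terms vanish. Put
\[
\widetilde W_g(v)=\sum_{g_1+g_2=g}\big(\bF_{g_1}\big)_{2g_2}(0).
\]
This function is holomorphic near $[0,1]$. By Lemma~\ref{lem:conc}, Proposition~\ref{prop:obs} and \eqref{eq:rec},
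\begin{equation}\label{eq:both}
W_N(v)=\sum_{g<K}\hbar^{2g}\,\widetilde W_g(v)+O(\hbar^{2K}),
\end{equation}
both at $v=1$ and uniformly for $|v|\le\hbar^3$.

On this small disc $\mathcal Z(v)$ does not vanish, so $W_N$ is holomorphic. Cauchy's formula on the boundary circle gives
\[
W_{N,k}=\sum_{g<K}\hbar^{2g}\,[v^k]\widetilde W_g+O(\hbar^{2K-3k}).
\]
As $K$ is arbitrary, $W_{N,k}$ has the expansion claimed, and $W_g$ is the Taylor series of $\widetilde W_g$ at $0$. This proves (1). Statement (2) is then \eqref{eq:both} at $v=1$.

The function $\widetilde W_g$ is jointly holomorphic in $v$ and in the areas, near $[0,1]\times\{(t_0,\dots,t_f)\}$. For nearby real areas, the argument above still identifies its Taylor series in $v$ with the string series. This proves (3).

For (4), repeat the construction with the family of Proposition~\ref{prop:curve}(b). It produces a function holomorphic on $|v|<2$. By setting (B), its Taylor series is again $W_g$, which therefore has radius of convergence at least $2$.
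\end{proof}

\section{The expansion for $U(N)$ and theta functions}\label{sec:U}

In this section we restore the $U(1)$ charge. Every signature is $\lambda+n$ for a unique $\lambda\in\Lambda_N$ and $n\in\mathbb Z$. The function $\bF$ depends only on the restriction of the representation to $SU(N)$. Hence \eqref{eq:cas} and \eqref{eq:FbF} give
\begin{equation}\label{eq:shift}
\cas(\lambda+n)=\bcas(\lambda)+(s+n)^2,\qquad\F(\lambda+n)=\bF(\lambda)\,e^{-\hbar A(s+n)-\hbar^2B/2}.
\end{equation}
Write $\E$ for the mean over $\Lambda_N$ with the weights $w_1$. Poisson summation in $n$ yields the exact formula
\begin{equation}\label{eq:poisson}
\E^{U(N)}[\W]=e^{\hbar^2(A^2/T-B)/2}\,
\frac{\sum_{k\in\mathbb Z}e^{-2\pi^2k^2/T+2\pi ik\hbar A/T}\,\E\big[\bF\,e^{2\pi iks}\big]}{\sum_{k\in\mathbb Z}e^{-2\pi^2k^2/T}\,\E\big[e^{2\pi iks}\big]} .
\end{equation}

\begin{definition}[Theta constants]
With the notation of Proposition~\ref{prop:curve}(a), put
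\[
J=\int_b^a\frac{du}{|\sigma(u)|},\qquad Q=e^{-2\pi J/T},\qquad\Theta_j=\sum_{k\in\mathbb Z}k^{2j}Q^{k^2}.
\]
\fin
\end{definition}

\begin{theorem}[Expansion for $U(N)$]\label{thm:UN}
Let $T>\pi^2$. For each Wilson observable $\W$ there are polynomials $\Phi_n^\W(\theta)$, of the parity of $n$, with $\Phi^\W_0=W_0(1)$ and $\Phi^\W_{2g}(0)=W_g(1)$, such that, as asymptotic series in $\hbar$,
\[
\E^{U(N)}[\W]\sim e^{\hbar^2(A^2/T-B)/2}\,
\frac{\sum_{n\ge0}\hbar^n\sum_{k\in\mathbb Z}Q^{k^2}e^{2\pi ik\hbar A/T}\,\Phi_n^\W(2\pi k)}{\sum_{n\ge0}\hbar^n\sum_{k\in\mathbb Z}Q^{k^2}\,\Phi_n^{1}(2\pi k)} .
\]
In particular $\E^{U(N)}[\W]$ has a complete expansion in $N^{-2}$. Its leading term is $W_0(1)$, and its coefficients are polynomials in the ratios $\Theta_j/\Theta_0$.
\end{theorem}

\begin{proof}
Let $\varphi(\theta)=\E[e^{i\theta s}]$, so that $\varphi'(\theta)=iN\,\E[q\,e^{i\theta s}]$. Apply Proposition~\ref{prop:rec} to $F=q$ in setting (A).\textbf{Step 1: the first two terms.} As $\rho_*$ is even, $q_0=0$. Let $\delta$ be the preimage of $(P_+e^{y},-P_-e^{-y})$ under the differential \eqref{eq:lin}. By \eqref{eq:D}, $q_1=i\Sigma\theta$ with $\Sigma=-q(\delta)$.

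Since $P_\pm\Rr_\pm=0$, this pair equals $\frac12(P_+S_+,P_-S_-)$. Put $\beta=\frac12(Tq(\delta)-1)$. Then $S_\pm(\delta+\beta)$ is holomorphic inside the two curves, so $\sigma(\delta+\beta)$ is entire. Expanding at infinity and using the value of $c$, we find
\[
\sigma(z)\big(\delta(z)+\beta\big)=\beta(z^2-c)+\frac1T .
\]
The function $\delta+\beta$ has no period around $[b,a]$. With \eqref{eq:dy}, this gives $2\pi\beta+J=0$, that is
\begin{equation}\label{eq:Sigma}
\Sigma+\frac1T=\frac J{\pi T}.
\end{equation}

\textbf{Step 2: the characteristic function.} By \eqref{eq:rec} and Lemma~\ref{lem:conc},
\[
\varphi'(\theta)=\Big(-\Sigma\theta+i\sum_{2\le n\le K}\hbar^{n-1}q_n(\theta)\Big)\varphi(\theta)+O\big(\hbar^{K}(1+|\theta|)^{K+1}\big),\qquad\varphi(0)=1 .
\]
Thus $\varphi(\theta)\to e^{-\Sigma\theta^2/2}$, and $\Sigma\ge0$ because $|\varphi|\le1$. We now iterate the variation of constants formula, whose kernel $e^{-\Sigma(\theta^2-\theta'^2)/2}$ is at most $1$ for $|\theta'|\le|\theta|$. This gives
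\[
\varphi(\theta)=e^{-\Sigma\theta^2/2}\sum_{n<K}\hbar^n\Phi^1_n(\theta)+O\big(\hbar^K(1+|\theta|)^{C}\big),
\]
with $C$ depending on $K$, and with polynomials $\Phi_n^1$ of the parity of $n$.

\textbf{Step 3: summation.} By Propositions~\ref{prop:obs} and~\ref{prop:rec}, $\E[\bF e^{i\theta s}]$ has an expansion of the same form. We call its polynomials $\Phi_n^\W$; their values at $\theta=0$ are given by Theorem~\ref{thm:main}. Insert these expansions in \eqref{eq:poisson}. The errors are summable thanks to the factor $e^{-2\pi^2k^2/T}$. By \eqref{eq:Sigma}, this factor combines with $e^{-2\pi^2\Sigma k^2}$ into $Q^{k^2}$. The summands are invariant under $(\hbar,k)\mapsto(-\hbar,-k)$, so the odd powers of $\hbar$ cancel.
\end{proof}

\section{Example: the simple loop}\label{sec:ex}

Take $f=1$ and $\W=\tr U_1$, so that $A=B=t_1$. Pieri's rule and the residues computed in Lemma~\ref{lem:loop} give
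\[
\F(\lambda)=\hbar\sum_{\lambda'\subset\lambda\otimes\mathbb C^N}\frac{d_{\lambda'}}{d_\lambda}\,e^{-t_1(\cas(\lambda')-\cas(\lambda))/2}=\frac1{2\pi i}\oint\Y_\lambda(z)\,e^{-t_1z}\,dz ,
\]
the contour being a large circle. The profiles along the path of Proposition~\ref{prop:curve}(a) are even, so
\[
W_0(v)=\frac1{2\pi i}\oint\frac{z+1/2}{z-1/2}\,e^{\omega_*(v)(z)-t_1z}\,dz .
\]
At $v=1$ this is the formula of \cite{Bou,DaK,DN} for the master field. At $v=0$ it gives $W_{0,0}=e^{-t_1/2}$.

The two signatures of degree one have weight $vN^2e^{-T/2}$ to leading order. Their functions $\omega_\lambda$ are $\phi_{1/2}$ and $-\phi_{-1/2}$, and their values of $q$ are opposite. Therefore
\[
W_{0,1}=\frac{e^{-T/2}}{2\pi i}\oint\frac{z+1/2}{z-1/2}\Big(\frac1{(z-1/2)^2}-\frac1{(z+1/2)^2}\Big)e^{-t_1z}\,dz
=e^{-t_0/2}+\Big(\tfrac12t_1^2-t_1-1\Big)e^{-t_1-t_0/2}.
\]
We recover the terms displayed in \eqref{eq:intro}.

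\section{Conclusion and outlooks}\label{sec:concl}

We have shown that the string series of Gross and Taylor give the complete large $N$ expansion of all $SU(N)$ Wilson loops on the sphere for $T>\pi^2$, and we have found the theta function corrections for $U(N)$.

For $\pi^2<T<T_0$, we sum the series by analytic continuation along $[0,1]$, and we do not prove that they converge at $v=1$. Taylor's numerical study of the free energy \cite{Tay} suggests that they do. Proving it would require following the spectral curves of Appendix~\ref{app:curve} over the whole complex disc $|v|\le1$.

Proposition~\ref{prop:obs} makes no assumption on the area. It should therefore also serve in the critical window around $T=\pi^2$, where the two bands merge and our classical solutions stop being regular. We expect similar statements for the orthogonal and symplectic groups and for the projective plane, where odd powers of $1/N$ should appear.

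\appendix

\section{Proof of Lemma~\ref{lem:coef}}\label{app:coef}

For $m=0$ we have $\F_\bm=1$, so let $m\ge1$. Let $\mathcal S$ be the set of probability densities on $[-1,1]$ bounded by $1$, and let $\mathcal S_N\subset\mathcal S$ be the set of profiles of signatures of $U(N)$ supported in $[-1,1]$. We regard polynomials in the moments as functions on $\mathcal S$.

\medskip

\textbf{Step 1: values on $\mathcal S$ control the coefficients.} We claim that there is an absolute constant $C_1$ such that, for $P$ of weighted degree at most $m$,
\begin{equation}\label{eq:norming}
\|P\|\le C_1^m\sup_{\mathcal S}|P| .
\end{equation}
Let $\mathsf L_k$ be the Legendre polynomials. For $x\in[-1,1]^m$, the density $\rho=\frac12+\sum_{k=1}^m2^{-k-1}x_k\mathsf L_k$ lies in $\mathcal S$. The coordinate $x_k=2^k(2k+1)\int\mathsf L_k\rho$ is an affine function of $\mu_1,\dots,\mu_k$ of norm at most $C^k$. Conversely, $\mu_k$ is affine in $x_1,\dots,x_k$.

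So $P$ is a combination of products $\prod_k\mathsf T_{l_k}(x_k)$ of Chebyshev polynomials with $\sum_k kl_k\le m$. There are at most $2^m$ such products. By orthogonality, each coefficient is at most $2^m\sup_{\mathcal S}|P|$. The norm is submultiplicative, so each product has norm at most $C^m$. This proves \eqref{eq:norming}.

\medskip

\textbf{Step 2: a fine grid suffices.} Let $N$ be even, and let $\rho\in\mathcal S$ have distribution function $\mathsf F$. Select the cells of the grid over which $\lfloor N\mathsf F\rfloor$ increases. This defines $\rho'\in\mathcal S_N$, whose distribution function is within $2\hbar$ of $\mathsf F$. Integrating by parts, the moments of $\rho$ and $\rho'$ differ by at most $4\hbar$. All these moments are at most $1$ in absolute value, so $|P(\rho)-P(\rho')|\le4m\hbar\|P\|$. If $N_1$ is the least even integer above $8mC_1^m$, then \eqref{eq:norming} gives
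\begin{equation}\label{eq:norming2}
\|P\|\le2C_1^m\sup_{\mathcal S_{N_1}}|P| .
\end{equation}

\textbf{Step 3: separating the powers of $\hbar$.} Fix $\rho\in\mathcal S_{N_1}$. Subdividing the cells shows that $\rho\in\mathcal S_{jN_1}$ for every integer $j\ge1$. Consider the polynomial
\[
R(\tau)=\sum_{g=0}^m\tau^gN_1^{-2g}P_{\bm,g}(\rho).
\]
By Lemma~\ref{lem:poly}, $R(j^{-2})$ is a value of $\F_\bm$ for the group $U(jN_1)$. By Lemma~\ref{lem:crude}, $|R(j^{-2})|\le C^m$ for $j=1,\dots,m+1$, with $C$ depending only on $r$.

The Lagrange polynomials for these nodes are $\prod_{i\ne j}j^2(i^2\tau-1)/(i^2-j^2)$. We have
\[
\prod_{i\ne j}|i^2-j^2|=\frac{(m+1-j)!\,(m+1+j)!}{2j^2}\ge\frac{(m+1)!^2}{2j^2},
\]
so their coefficient of $\tau^g$ is at most $2e^{2m+2}(m+1)^{3g}$ in absolute value. Hence $|P_{\bm,g}(\rho)|\le C^m\big(N_1^2(m+1)^3\big)^g$. Since $N_1\le C^m$, the lemma follows from \eqref{eq:norming2}.

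\section{Proof of Proposition~\ref{prop:curve}}\label{app:curve}

\subsection{A family of curves}

Let $T>\pi^2$. For $\kappa\in[0,1]$, define $M>2\kappa/T$ by
\begin{equation}\label{eq:M}
\frac1\pi\int_0^\pi\frac{1+\kappa\cos\vartheta}{h(\vartheta)}\,d\vartheta=2,\qquad h(\vartheta)=\sqrt{M+\frac{2\kappa}T\cos\vartheta}.
\end{equation}
The left-hand side is strictly decreasing in $M$ and tends to $0$ at infinity. As $M\downarrow2\kappa/T$, it tends to $+\infty$ if $\kappa<1$, and to $2\sqrt T/\pi$ if $\kappa=1$. The last number exceeds $2$ precisely because $T>\pi^2$. So $M$ exists, is unique, and is continuous in $\kappa\in[0,1]$. Put
\[
a^2=M+\frac{2\kappa}T,\qquad b^2=M-\frac{2\kappa}T>0,\qquad c=M-\frac2T .
\]
Then $c\le b^2$, with equality only for $\kappa=1$.

Let $\nu$ be the image under $h$ of the measure $(1+\kappa\cos\vartheta)\,d\vartheta/(2\pi h)$. By \eqref{eq:M} it is a probability measure on $[b,a]$, and its mean is $\frac12$. Hence $\rho^\kappa(u)=\nu\big((|u|,\infty)\big)$ is an even probability density. It equals $1$ on $(-b,b)$, and $\rho^0=\rho_0$. Let $\omega^\kappa$ be the Cauchy transform of $\rho^\kappa-\rho_0$. Then $q(\omega^\kappa)=0$, and the associated function $y$ is
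\[
y(z)=\int\log\frac{z+h}{z-h}\,d\nu(h)-\frac{Tz}2 .
\]
Differentiating,
\begin{equation}\label{eq:yprime}
y'(z)=-\frac1\pi\int_0^\pi\frac{1+\kappa\cos\vartheta}{z^2-h(\vartheta)^2}\,d\vartheta-\frac T2=-\frac T2\,\frac{z^2-c}{\sigma(z)} .
\end{equation}
Here $\sigma$ is negative on $(-b,b)$.

Let $\kappa>0$. On $(b,a)$ the two boundary values of $y'$ are opposite and imaginary. So $y_++y_-$ is the real constant $\gamma=2y(a)$ there. With $v=e^{-\gamma}$, the function $\Rr_+$ has no jump on $[b,a]$. It is bounded near this segment, hence holomorphic in the right half-plane. As $y$ is odd, $\Rr_-$ is holomorphic in the left half-plane. Thus $\Nn_v(\omega^\kappa)=0$. The second formula of \eqref{eq:dy} expresses that $\operatorname{Im}y_+=-\pi\rho^\kappa$ varies by $\pi$ along $[b,a]$.

We have $y(a)\ge\log\frac{a+b}{a-b}-\frac{Ta}2$, so $v\to0$ as $\kappa\to0$; we set $v=0$ at $\kappa=0$. On the other hand $\operatorname{Re}y(0)=0$, so
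\[
\gamma=T\int_0^b\frac{u^2-c}{|\sigma(u)|}\,du .
\]
This is negative for $\kappa=1$. Hence there is a first $\kappa_*\in(0,1)$ at which $v=1$.

For $0<\kappa\le\kappa_*$ we have $\gamma\ge0$, and we claim that
\begin{equation}\label{eq:ineq}
\operatorname{Re}y<\gamma/2\quad\text{on }(0,b)\cup(a,\infty).
\end{equation}
On $(a,\infty)$, $y$ is strictly decreasing. On $(0,b)$, the derivative of $\operatorname{Re}y$ has the sign of $u^2-c$. So $\operatorname{Re}y$ goes from $0$ to $\gamma/2$, either increasing or first decreasing and then increasing. This proves \eqref{eq:ineq}. We take $\rho_*=\rho^{\kappa_*}$. Since $V_*'=-2\operatorname{Re}y$ and $\gamma=0$ at $\kappa_*$, the potential $V_*$ has the properties stated.

\subsection{Regularity}

The function $S_+^2=\Rr_+^2-4v$ is holomorphic in the right half-plane and depends continuously on $\kappa$. For $0<\kappa\le\kappa_*$, we have $S_+=2\sqrt v\sinh(y-\gamma/2)$. It does not vanish on $(0,b)\cup(a,\infty)$, by \eqref{eq:ineq}, nor on $(b,a)$, where $0<\rho^\kappa<1$. By \eqref{eq:yprime} and $c<b^2$, the zeros of $S_+^2$ at $a$ and $b$ are simple. For $\kappa=0$, its only zero is a double zero at $a=b=\frac12$.

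Choose $\epsilon$ and $L$ so that $[b,a]\subset(\epsilon,L)$ for all $\kappa\in[0,\kappa_*]$. By compactness, for $\varrho_0$ small, none of these functions $S_+^2$ has another zero within distance $2\varrho_0$ of $I_+$. As $S_+$ and $\sigma$ both change sign across $(b,a)$, the ratio $S_+/\sigma$ is holomorphic without zeros in that neighbourhood. The same holds on the left by symmetry.

We now show that the differential \eqref{eq:lin} is invertible. On $\Gamma_+^\varrho$ the function $S_+$ has winding number $1$. We may thus write $S_+=(z-\frac12)e^{g_{\rm in}+g_{\rm out}}$, with $g_{\rm in}$ holomorphic inside the curve and $g_{\rm out}$ holomorphic outside it, including at infinity. The map $h_+\mapsto P_+(S_+h_+)$ sends functions that are $O(z^{-2})$ bijectively onto functions that are $O(z^{-1})$. Its inverse is $h\mapsto(z-\frac12)^{-1}e^{-g_{\rm out}}P_+(e^{-g_{\rm in}}h)$. The same holds on the left. The other terms of \eqref{eq:lin} are compact, so the differential is Fredholm of index $0$.

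Let $\delta$ be in its kernel, and write $q=q(\delta)$. Then $\sigma(\delta+\frac T2q)$ extends to an entire function. At infinity, $\delta=qz^{-2}+O(z^{-3})$ and $\sigma=z^2-M+O(z^{-2})$, so this entire function is $\frac T2q(z^2-c)$. By \eqref{eq:yprime},
\[
\delta+\frac T2q=-q\,y' .
\]
The integral of the left-hand side over $\Gamma_+^\varrho$ is $0$, whereas that of $y'$ is $-2\pi i$. Hence $q=0$ and $\delta=0$. So every $\omega^\kappa$ with $0\le\kappa\le\kappa_*$ is a regular solution.

By the implicit function theorem, the solution near $\omega^\kappa$ is unique and holomorphic in $v$. As $\kappa\mapsto\omega^\kappa$ is injective, the continuous map $\kappa\mapsto v$ is locally injective. It is therefore a homeomorphism from $[0,\kappa_*]$ onto $[0,1]$. This proves part (a).

\subsection{Large area}

Near $I_\pm$, use the variable $\zeta$ defined by $z=\pm(\frac12+\zeta/T)$, and compute the norms in this variable. The curves no longer depend on $T$, and
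\[
Te^{-T/4}\,\Rr_\pm=\mathsf E_\pm^{-1}+vT^2e^{-T/2}\,\mathsf E_\pm,\qquad
\mathsf E_\pm=\frac{1+\zeta/T}{\zeta}\exp\Big(-\frac\zeta2\pm\omega\pm\frac T2q(\omega)\Big).
\]
For $\omega=h_++h_-$ in the unit ball, $Tq(\omega)=O(T^{-1})$, and $h_\mp$ is $O(T^{-2})$ on the curve around $I_\pm$. As $T\to\infty$, the map $Te^{-T/4}\Nn_v$ therefore converges to
\[
(h_\pm)_\pm\longmapsto\big(P_\pm\big[\zeta\,e^{\zeta/2\mp h_\pm}\big]\big)_\pm ,
\]
uniformly on the unit ball, for $|v|\le2$ and for $T\varrho\in[1,2]$. The limit vanishes at $0$. Its differential there has the inverse $h\mapsto\mp\zeta^{-1}P_\pm(e^{-\zeta/2}h)$, which is bounded uniformly in $\varrho$.

By Cauchy's estimates and the contraction principle, there is an absolute $T_0$ such that, for $T\ge T_0$, the map $\Nn_v$ has a unique zero in a fixed small ball. This zero is holomorphic in $v$ and vanishes at $v=0$, and the differential there is invertible. The zeros obtained for different values of $\varrho$ agree near $v=0$, hence for all $|v|<2$. This proves part (b).

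\section{Proof of Lemma~\ref{lem:conc}}\label{app:conc}

\subsection{Setting (B)}

Every representation of degree $k$ occurs in $(\mathbb C^N\oplus\overline{\mathbb C^N})^{\otimes k}$, so $\sum_{\deg\lambda=k}d_\lambda^2\le(2N)^{2k}$. By \eqref{eq:bF} and $\bcas\ge0$, both $|w_v(\lambda)|$ and $|w_v(\lambda)\bF(\lambda)|$ are at most $|v|^kd_\lambda^2$. Also $|q|\le\hbar^2k$. For $|v|\le\hbar^3$, the signatures of degree $k$ thus contribute at most $(k+2)(4\hbar)^k$, and $\mathcal Z(v)=1+O(\hbar)$.

For fixed $k$ and large $N$, all signatures of degree at most $k$ lie in $\G^\circ(\eta)$, because $\omega_\lambda=O(\hbar^2)$ and $\omega_*(v)=O(\hbar^3)$. As $k$ is arbitrary, the lemma follows.

\subsection{Setting (A)}

The weights are now positive. Let $\mathbb P$ be the probability measure on all signatures proportional to $d_\lambda^2e^{-T\cas(\lambda)/2}$, that is, to
\begin{equation}\label{eq:gas}
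\prod_{i<j}(u_i-u_j)^2\prod_ie^{-NTu_i^2/2}.
\end{equation}
By \eqref{eq:shift}, its image in $\Lambda_N$ has a density with respect to $w_1/\mathcal Z(1)$ that is proportional to $\sum_ne^{-T(s+n)^2/2}$. This density lies between two positive constants, so we may work with $\mathbb P$.

\medskip

\textbf{Step 1: the extreme particle.} Suppose that a particle of largest modulus is at $u$, and move it to an empty site $u'\in[-1,1]$. The other particles satisfy $|u-u_j|\le2|u|$. They are $\hbar$-separated from each other and from $u'$, so $\prod_j|u'-u_j|\ge C^{-N}$. Hence there is $L_0>a$, depending only on $T$, such that the weight \eqref{eq:gas} is multiplied by at least $e^{NTu^2/4}$ when $|u|\ge L_0$. For given $u$, this map is at most $3N$-to-one. Therefore
\begin{equation}\label{eq:tail}
\mathbb P(\text{a particle of largest modulus is at }u)\le3Ne^{-NTu^2/4},\qquad|u|\ge L_0 .
\end{equation}

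\textbf{Step 2: the profile.} There are at most $C^N$ configurations with all particles in $[-L_0,L_0]$. For each of them, the logarithm of \eqref{eq:gas} equals $-N^2\mathcal I(\rho_\lambda)+O(N\log N)$, where
\[
\mathcal I(\rho)=\frac T2\int u^2\rho(u)\,du-\iint\log|u-u'|\,\rho(u)\rho(u')\,du\,du' .
\]
The probability densities bounded by $1$ on $[-L_0-1,L_0+1]$ form a compact set for the uniform distance between distribution functions, and $\mathcal I$ is continuous on it. The properties of $V_*$ give $\int V_*(\rho-\rho_*)\ge0$ on this set. The logarithmic energy of $\rho-\rho_*$ is positive unless $\rho=\rho_*$. So $\rho_*$ is the unique minimizer of $\mathcal I$.

Moreover $\rho_*$ is a limit of profiles, by the rounding used in Appendix~\ref{app:coef}. Consequently, for each $\eta'>0$, these configurations contribute at most $e^{-N^2/C}$ to the probability that $\rho_\lambda$ is at distance more than $\eta'$ from $\rho_*$.

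\medskip

\textbf{Step 3: no holes near the origin.} Let all particles lie in $[-L_0,L_0]$, and let $\rho_\lambda$ be within $\eta'$ of $\rho_*$. For $\eta'$ small and $N$ large, some particle $u$ lies in $[b,a]$. If a site $u'\in[-b/2,b/2]$ is empty, move $u$ to $u'$. The particles are $\hbar$-separated, so the logarithm is uniformly integrable against their empirical measure. The weight is therefore multiplied by
\[
\exp\Big(N\big(V_*(u)-V_*(u')+o(1)\big)\Big),
\]
where $o(1)$ tends to $0$ as $\eta'\to0$ and $N\to\infty$. We have $V_*(u)-V_*(u')\ge V_*(b)-V_*(b/2)>0$, and the map is at most $CN^2$-to-one. Such configurations thus have probability at most $e^{-N/C}$ for large $N$.

\medskip

\textbf{Step 4: normalization.} Outside an event of probability $O(e^{-N/C})$, the profile is within $\eta'$ of $\rho_*$, has no hole in $[-b/2,b/2]$, and has all its particles in $[-L_0,L_0]$. As $\rho_*$ is even and equal to $1$ near the origin, the middle particle is then $O(\eta'+\hbar)$. Passing to the representative in $\Lambda_N$ translates the profile by that amount.

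Take $\epsilon<b/4$ and $L>L_0+3$. For $\eta'$ small and $N$ large, this representative is confined with a fixed margin, and $\|\omega_\lambda-\omega_*(1)\|<\eta/2$. A move across a corner changes $\omega_\lambda$ by $O(\hbar^2)$, so the representative lies in $\G^\circ(\eta)$.

Finally, normalization at most doubles $\max_i|u_i|$, up to $\hbar$. By Lemma~\ref{lem:crude}, $1+|q|+|\bF|\le CN^re^{C\max_i|u_i|}$. Together with \eqref{eq:tail}, this shows that the exceptional event contributes an exponentially small amount, and the lemma is proved.

\end{document}
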